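\documentclass[a4paper,10pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{times}

\title{Locally acyclic cluster algebras, reddening sequences\\ and canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\maketitle

\begin{abstract}
The general theory of canonical bases for cluster algebras assumes the existence of a reddening sequence. We characterize this hypothesis. A skew-symmetrizable matrix has a reddening sequence if and only if its $g$-vector fan is not contained in a half-space, and if and only if its min-plus exchange relations have no non-zero non-negative solution. It follows that every locally acyclic cluster algebra has a reddening sequence. Furthermore, we show that if all theta functions are polynomials, then the only obstruction is a subseed graded like the Markov quiver.
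\end{abstract}

\section{Introduction}

Fomin-Zelevinsky \cite{FZ1} designed {\it cluster algebras} as a tool for understanding Lusztig's {\it dual canonical basis}. Lampe \cite{Lampe} confirmed the expected relationship for a family of quantum unipotent subgroups of type $A$: they are quantum cluster algebras, and their cluster variables belong to the dual canonical basis. Kang-Kashiwara-Kim-Oh \cite{KKKO} and Qin \cite{QinDual} have since proved that this basis contains the cluster monomials for all quantum unipotent subgroups. It is natural to ask how far the picture extends beyond Lie theory.

Lampe's algebras are built from injective modules and their Auslander-Reiten translates, and they have a special feature. Some sequence of mutations leads to a cluster whose $g$-vectors are the negatives of the initial ones. Such a sequence is called {\it reddening} or {\it green-to-red}, see Keller \cite{Keller} and Muller \cite{MullerGreen}, and the seed is called {\it injective-reachable}. This is the standing hypothesis for Qin's triangular bases \cite{QinTri}, which generalize the dual canonical basis. It is also the hypothesis for his classification of bases and his construction of generic bases \cite{QinBases}.

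Reddening sequences have been found family by family. Let us mention the work of Goncharov-Shen \cite{GS} on local systems and the work of Bucher-Machacek \cite{BM} on Banff quivers. Their absence has been proved for particular quivers by Ladkani \cite{Lad}, Seven \cite{Seven} and Lawson-Mills \cite{LM}. Mills \cite{Mills} conjectured that their existence is tied to Muller's {\it local acyclicity} \cite{MullerLA} and to the equality of the cluster algebra with its upper cluster algebra.

Gross-Hacking-Keel-Kontsevich \cite{GHKK} work with two conditions that look much weaker. The cluster complex is {\it large} if, for some seed, the $g$-vectors do not lie in a half-space. There are {\it enough global monomials} if every non-zero tropical valuation is negative on some cluster monomial. They obtain the implications
$$\text{reddening sequence}\ \Longrightarrow\ \text{large cluster complex}\ \Longrightarrow\ \text{enough global monomials},$$
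and they deduce the full Fock-Goncharov conjecture from the condition in the middle.

In this article we reverse both arrows. We allow real valuations in the last condition; for finitely generated cluster algebras this makes no difference. Theorem \ref{Main}, the main theorem, asserts that the three conditions are equivalent for every skew-symmetrizable matrix. As a consequence, every locally acyclic cluster algebra has a reddening sequence, and enough global monomials already imply the full Fock-Goncharov conjecture. Theorem \ref{Dichotomy} explains the remaining gap. If all theta functions are polynomials but there is no reddening sequence, then some subseed has a non-trivial non-negative grading, as the Markov quiver does.

The proof does not write down a mutation sequence. We tropicalize products of cluster variables to obtain convex functions, and we show that their minima cannot leave the cluster complex under a deformation. The functions are sums of tropical $F$-polynomials, which have been studied by Fei \cite{Fei} and Cao \cite{Cao}, and the minimization is similar in spirit to Kempf's \cite{Kempf}. Lemma \ref{Face} extends a restriction theorem of Muller \cite{MullerGreen} and Cao-Li \cite{CL}. The growth estimate in Lemma \ref{Algebraic} follows \cite[Section 8]{GHKK}.

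We do not settle the conjecture that every real element of the dual canonical basis is a cluster monomial. Our method only gives the criterion of Remark \ref{Criterion}.

\section{Cluster algebras and theta functions}

\subsection{Seeds and tropical points}

Let $I=\{1,\ldots,n\}$ and let $B=(b_{ij})$ be an integer $I\times I$ matrix such that $d_ib_{ij}=-d_jb_{ji}$ for positive integers $d_i$. We write $[a]_+=\max(a,0)$, we denote the unit vectors by $e_i$, and we put $\one=e_1+\ldots+e_n$.

We work in the cluster algebra of $B$ with principal coefficients, see \cite{FZ4}. A seed $t$ has an exchange matrix $B^t$ and an extended cluster $x_1,\ldots,x_{2n}$, whose last $n$ members are frozen and invertible. The columns $b_1,\ldots,b_n$ of the extended exchange matrix form a basis of a direct summand of $\Z^{2n}$. We omit $t$ when it is clear. With $y_j=x^{b_j}$, mutation at $k$ is given by
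\begin{align}\label{Exchange}
x_kx_k'=x^{[-b_k]_+}(1+y_k),\qquad y_k'=y_k^{-1},\qquad y_j'=y_jy_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}\quad(j\neq k).
\end{align}
Every cluster variable is a Laurent polynomial with non-negative coefficients in every extended cluster \cite{FZ1,GHKK}. There is a Poisson bracket that is log-canonical in every seed and satisfies $\{x_i,y_k\}=\delta_{ik}d_kx_iy_k$, see Gekhtman-Shapiro-Vainshtein \cite{GSV}.

A {\it tropical point} is a family of vectors $g=g^t\in\R^n$, one for every seed, that transform under mutation at $k$ by $g_k'=-g_k$ and
\begin{align}\label{Trop}
g_i'=\begin{cases}g_i+[b_{ik}]_+g_k,&\text{if } g_k\geq0;\\ g_i+[-b_{ik}]_+g_k,&\text{if } g_k\leq0;\end{cases}\qquad(i\neq k).
\end{align}
The same formula defines {\it extended} tropical points with $2n$ coordinates. Every seed is a {\it chart} for the set of tropical points. Let $\Delta^+$ (respectively $\Delta^-$) be the set of tropical points that lie in the closed positive (respectively negative) orthant of some chart. Formula (\ref{Trop}) shows that $\Delta^-(B)=-\Delta^+(-B)$.

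We recall some facts from \cite{GHKK}, see also \cite{MullerGreen} and \cite[Section 2]{QinBases}. In every chart, the faces of these orthants form simplicial fans $\Delta^+$ and $\Delta^-$, whose maximal cones are chambers of the scattering diagram. The integral points of $\Delta^+$ are the $g$-vectors of the cluster monomials. If $\Delta^+$ and $\Delta^-$ have a common interior point, then they are equal, and this happens if and only if $B$ has a reddening sequence.

\begin{definition}
A {\it restriction} of $B$ is a principal submatrix $B_J^t$, where $t$ is a seed and $J\subseteq I$. It is {\it proper} if $J\neq I$. We write $g_J$ for the projection of $g^t$ to $\R^J$.
\end{definition}

Note that the projection commutes with mutations at vertices of $J$.

\subsection{Theta functions}

For every seed and every $g\in\Z^{2n}$ there is a {\it theta function} $\vartheta_g=x^gF_g(y)$. The power series $F_g$ has coefficients in $\N$ and constant term $1$. It only depends on the exchange matrix and on the first $n$ coordinates of $g$. If $n=1$, then $F_g=(1+y)^{[-g_1]_+}$. We use the following results of \cite[Sections 1, 3, 6, 7]{GHKK}.

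\begin{itemize}
\item[(T1)] Cluster monomials are theta functions. If $F_g$ is a polynomial, then the expansion of $\vartheta_g$ in any other seed is the theta function of the same extended tropical point.
\item[(T2)] There is a formal expansion $\vartheta_p\vartheta_q=\sum_r\alpha(p,q,r)\vartheta_r$ with $\alpha(p,q,r)\in\N$. The structure constants only depend on the extended tropical points $p,q,r$. In every seed they vanish unless $r\in p+q+\sum_j\N b_j$, and $\alpha(p,q,p+q)=1$.
\item[(T3)] Wall-crossing from the positive to the negative orthant defines an automorphism $\sigma$ of the ring of formal Laurent series in the $y_j$. It fixes the frozen variables and preserves the form $d\log x_1\wedge\ldots\wedge d\log x_{2n}$. The series $\sigma(\vartheta_g)$ has non-negative coefficients and exponents in $g+\sum_j\N b_j$. If $r_i\leq0$ for all $i\in I$, then $\sigma(\vartheta_r)=x^r$. If $r_i<0$ for all $i\in I$, then $x^r$ occurs in $\sigma(\vartheta_g)$ only for $g=r$.
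\item[(T4)] Setting $y_r=0$ for all $r\notin J$ turns $F_g$ into the series $F_{g_J}$ of the matrix $B_J$.
\end{itemize}

The last property holds because the consistent scattering diagram is determined by its incoming walls; compare Muller \cite{MullerGreen}.

\subsection{Tropical friezes}

\begin{definition}
A {\it frieze} is a family of vectors $u=u^t\in\R^n$ that transform under mutation at $k$ by $u_i'=u_i$ for $i\neq k$ and
\begin{align}\label{Frieze}
u_k+u_k'=\min\Big(\sum_{i\in I}[b_{ik}]_+u_i,\ \sum_{i\in I}[-b_{ik}]_+u_i\Big).
\end{align}
It is a {\it grading} if the two sums always agree. An {\it obstruction} is a non-zero frieze whose entries are non-negative in every seed. We say that $B$ is of {\it Markov type} if some grading is an obstruction.
\end{definition}

A frieze is determined by its vector in one seed, which is arbitrary. It is a grading if and only if $\sum_iu_ib_{ij}=0$ for all $j$ in that seed. Give $x_i$ the weight $u_i$ and the frozen variables the weight $0$. By positivity, the entry of the frieze at a cluster variable is the minimal weight of a monomial in its Laurent expansion. Thus, the absence of obstructions means that there are enough global monomials for all real valuations.

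\begin{example}
The Markov quiver is the oriented triangle with double arrows. All its mutations have the same shape, and the constant frieze $u=\one$ is a grading and an obstruction.
\end{example}

\begin{lemma}\label{Easy}
If there is a chart in which $\Delta^+$ is not contained in a closed half-space, then there is no obstruction. In particular, this is the case if $B$ has a reddening sequence.
\end{lemma}

\begin{proof}
The monomial $x^g$ occurs in the cluster variable with $g$-vector $g$. So an obstruction $u$ satisfies $\sum_iu_ig_i\geq0$ on $\Delta^+$. If $B$ has a reddening sequence, then $\Delta^+$ contains both orthants of every chart.
\end{proof}

\section{Initial forms of cluster variables}

Fix a seed $t$, a subset $J\subseteq I$, and a linear form $w$ on $\R^{2n}$ such that
\begin{align}\label{Generic}
\Big\{v\in\Z^n\colon \sum_jv_jw(b_j)=0\Big\}=\Z^J.
\end{align}
For a Laurent polynomial $f$ in the extended cluster of $t$, let $\ini(f)$ be the sum of its terms of minimal $w$-weight. Extend $\ini$ multiplicatively to fractions. Call a seed a {\it $J$-seed} if it arises from $t$ by mutations in $J$. The variables of a $J$-seed are homogeneous, and (\ref{Generic}) holds in every $J$-seed.

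\begin{lemma}\label{Face}
For every seed $s$ there is a $J$-seed with extended cluster $X_1,\ldots,X_{2n}$ such that the initial forms $\xi_1,\ldots,\xi_{2n}$ of the variables of $s$ are multiplicatively independent Laurent monomials
$$\xi_i=\prod_jX_j^{E_{ij}},\qquad\text{with } E_{ij}\geq0 \text{ for all } j\in J.$$
\end{lemma}

\begin{proof}
We begin with an observation. If the initial forms of the variables of a seed are algebraically independent, then the initial form of every cluster variable is a Laurent polynomial in them. This follows from the Laurent phenomenon. Apply it to the $J$-seed adjacent to $X$ in direction $j\in J$. By (\ref{Exchange}), a Laurent monomial in $X$ with a negative exponent at $X_j$ is not a Laurent polynomial in that seed. So the inequalities $E_{ij}\geq0$ are automatic.

We proceed by induction along a sequence of mutations starting at $t$. Suppose that the statement holds for $s$, and mutate $s$ at $k$. Let $Y=\ini(y_k)$, where $y_k$ belongs to $s$. This is a Laurent monomial in the $\xi_i$ with $i\neq k$. Let $Y_1,\ldots,Y_n$ be the $y$-variables of the $J$-seed. By (\ref{Exchange}) all seeds have the same field of $y$-variables. Hence $Y=\prod_jY_j^{a_j}$ for some non-zero $a\in\Z^n$.

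If $Y$ has non-zero weight, then $\xi_k'$ is $\xi_k^{-1}$ times a Laurent monomial in the other $\xi_i$, and we keep the $J$-seed.

Now assume that $Y$ has weight zero. Then $a\in\Z^J$ by (\ref{Generic}), and
\begin{align}\label{Tie}
\xi_k\xi_k'=M\cdot(1+Y)
\end{align}
for a monomial $M$ in the $\xi_i$ with $i\neq k$. By the observation, $X_j=\ini(X_j)$ is a Laurent polynomial in $\xi$. It is therefore a Laurent monomial $\prod_i\xi_i^{A_{ji}}$, and $A=E^{-1}$ is an integer matrix. Again by the observation, $X_j$ is a Laurent polynomial in $\xi_k'$ and the $\xi_i$ with $i\neq k$. In view of (\ref{Tie}) this forces $A_{jk}\geq0$.

The Poisson bracket is homogeneous, so $\{\xi_i,Y\}=\delta_{ik}d_k\xi_iY$. Computing $\{X_j,Y\}$ in two ways, we get $d_kA_{jk}=d_ja_j$ for $j\in J$ and $A_{jk}=0$ for $j\notin J$. Hence
$$\sum_{j\in J}E_{ij}A_{jk}=\delta_{ik},$$
and all summands are non-negative. If $A_{jk}>0$, then the column $j$ of $E$ vanishes outside of row $k$. Since $E$ is invertible, there is exactly one such $j$, and $E_{kj}=1$. Thus $Y$ is a positive power of $Y_j$. The vector $b_k$ is primitive and $E$ is unimodular, so $Y=Y_j$.

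We have shown that $X_j$ occurs in $\xi_k$ with exponent $1$ and does not occur in any other $\xi_i$. By (\ref{Tie}), $\xi_k'$ is $X_j'$ times a Laurent monomial in the $X_i$ with $i\neq j$. So the $J$-seed mutated at $j$ has the required property.
\end{proof}

\begin{corollary}\label{Projection}
The projection $g\mapsto g_J$ maps $\Delta^{\pm}(B)$ onto $\Delta^{\pm}(B^t_J)$, and it maps every maximal cone into a maximal cone. If $B$ has a reddening sequence, then so does every restriction.
\end{corollary}

\begin{proof}
Choose the $w(b_r)$ with $r\notin J$ to be positive and linearly independent over $\Q$. Then $\ini(x^gF_g)$ is obtained by setting $y_r=0$ for $r\notin J$. By Lemma \ref{Face}, the projected $g$-vectors of a cluster lie in a common cone of $\Delta^+(B^t_J)$. The orthants of the $J$-seeds show that the map is onto. For $\Delta^-$ replace $B$ by $-B$. The last statement follows by projecting the negative orthant.
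\end{proof}

\begin{proposition}\label{Extension}
If some restriction of $B$ is of Markov type, then $B$ has an obstruction.
\end{proposition}

\begin{proof}
Let $u\in\R^J$ define a non-zero non-negative grading of $B^t_J$. Extend it by zero to a linear form $w_0$ on $\R^{2n}$. Then $w_0(b_j)=0$ for $j\in J$. We claim that the corresponding frieze of $B$ is non-negative.

Let $x$ be a cluster variable. Choose $w$ satisfying (\ref{Generic}) so close to $w_0$ that the terms of $\ini(x)$ have minimal $w_0$-weight among the terms of $x$. By Lemma \ref{Face}, $\ini(x)$ is a Laurent monomial in a $J$-seed, with non-negative exponents at $J$. The variables at $J$ have non-negative $w_0$-weight and the others have weight zero. This proves the claim.
\end{proof}

\section{The polynomiality of the theta functions}

In this section we assume that $B$ has no obstruction, and we fix a seed.

\begin{lemma}\label{Algebraic}
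Every product of theta functions is a finite sum of theta functions, and every theta function is algebraic over $\Q(x_1,\ldots,x_{2n})$.
\end{lemma}

\begin{proof}
Let $s$ be a seed and let $\lambda$ be a linear form with $\lambda(b_j^s)\leq0$ for all $j$. By (T2), the function $\ell(g)=\lambda(g^s)$ satisfies $\ell(r)\leq\ell(p)+\ell(q)$ whenever $\alpha(p,q,r)\neq0$.

Suppose that all these functions are non-positive at a real extended tropical point $g\neq0$. Then $g^s=\sum_jv_j^sb_j^s$ with $v^s\geq0$ in every seed $s$. Comparing (\ref{Trop}) with matrix mutation, we find that $v_j'=v_j$ for $j\neq k$ and
$$v_k+v_k'=\min\Big(\sum_j[b_{kj}]_+v_j,\ \sum_j[-b_{kj}]_+v_j\Big).$$
So $u_j=d_jv_j$ is an obstruction, which is impossible.

By compactness, the maximum $L$ of finitely many functions $\ell$ is positive away from the origin. It is continuous and positively homogeneous, and it satisfies the same inequality. Hence products are finite sums. Moreover, the monomials of degree at most $N$ in the $2n+1$ theta functions $x_1,\ldots,x_{2n},\vartheta_g$ lie in a vector space of dimension $O(N^{2n})$. For large $N$ they are linearly dependent.
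\end{proof}

\begin{proposition}\label{Polynomial}
Every series $F_g$ is a polynomial.
\end{proposition}

\begin{proof}
Consider the exponents of the series $\sigma(x)$, where $x$ is a cluster variable, a frozen variable, or the inverse of a frozen variable. We claim that they span $\R^{2n}$ as a convex cone.

Suppose that a linear form $\lambda\neq0$ is non-negative on all of them. It vanishes on the frozen directions. Let $\nu(x)\geq0$ be the infimum of $\lambda$ on the exponents of $\sigma(x)$. The series have non-negative coefficients, so nothing cancels in sums and products. Therefore, $\nu$ satisfies (\ref{Frieze}). As there is no obstruction, $\nu=0$.

For $\varepsilon>0$ choose a linear form $\lambda_\varepsilon=\lambda+\varepsilon w_\varepsilon$ that is injective on $\Z^{2n}$. We take the $w_\varepsilon$ from a bounded set, with $w_\varepsilon(b_j)\geq1$ for all $j$. By (T3), only finitely many exponents of $\sigma(x_l)$ lie below a given value of $\lambda_\varepsilon$. So there is a unique minimal exponent $m_l$, and $\lambda_\varepsilon(m_l)\to\nu(x_l)=0$ for $\varepsilon\to0$.

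Since $\sigma$ preserves the logarithmic volume form, we have
$$\det\Big(x_j\frac{\partial\sigma(x_l)}{\partial x_j}\Big)_{1\leq j,l\leq 2n}=\prod_l\sigma(x_l).$$
The coefficients of $x^{m_1+\ldots+m_{2n}}$ on both sides show that $\det(m_1,\ldots,m_{2n})=1$. In particular, the $m_l$ are linearly independent.

Let $i\in I$. Apply $\sigma$ to an algebraic equation for $\vartheta_{-e_i}$ from Lemma \ref{Algebraic}. We obtain a non-trivial finite relation
$$\sum_{a,k}c_{a,k}\,\sigma(x)^a\,x_i^{-k}=0,$$
which does not depend on $\varepsilon$. Two different terms $(a,k)$ and $(a',k')$ must have the same minimal exponent, that is, $(k-k')e_i=\sum_l(a_l-a_l')m_l$. By linear independence $k\neq k'$. Applying $\lambda_\varepsilon$ and letting $\varepsilon\to0$ yields $\lambda(e_i)=0$. Thus $\lambda=0$, and this contradiction proves the claim.

By the claim and by positivity, there is a product $f$ of cluster variables and frozen Laurent monomials such that $\sigma(f)$ contains a monomial $x^r$ with $r=-N\one$ and $N>0$. By (T2) and (T3), $f$ is a non-negative combination of theta functions in which $\vartheta_r$ occurs. Since $f$ is a Laurent polynomial, so is $\vartheta_r$. By (T3) we have $\vartheta_r=\prod_{i\in I}\vartheta_{-e_i}^N$, so every $\vartheta_{-e_i}$ is a Laurent polynomial. Finally, every $\vartheta_g$ occurs in a product of the $x_i$, the $\vartheta_{-e_i}$ and a frozen Laurent monomial.
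\end{proof}

\section{Convex functions on the set of tropical points}\label{Convex}

Throughout this section we make the following assumption:
\begin{itemize}
\item[($*$)] All series $F_g$ are polynomials, and every proper restriction of $B$ has a reddening sequence.
\end{itemize}
It holds whenever $B$ has a reddening sequence, by Lemma \ref{Easy}, Proposition \ref{Polynomial} and Corollary \ref{Projection}.

\subsection{Admissible functions}

In a given chart put $\langle v,g\rangle=\sum_id_iv_ig_i$. Note that $\langle v,Bv'\rangle=-\langle v',Bv\rangle$. For an integral tropical point $h$ put
$$f_h(g)=\max\{\langle v,g\rangle\colon y^v\text{ occurs in }F_h\}.$$
This function is non-negative, and it vanishes on the negative orthant.

\begin{definition}
A function on the set of tropical points is {\it admissible} if it has the form
\begin{align}\label{Adm}
\varphi(g)=\langle\eta,g\rangle+\sum_hc_hf_h(g),\qquad\text{where}\quad B\eta=\sum_hc_hh.
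\end{align}
Here $\eta\in\R^n$, the $c_h$ are non-negative real numbers, and $h$ runs over finitely many integral points of $\Delta^+\cup\Delta^-$. We call $\varphi$ {\it strict} if $c_h>0$ for some $h$ in the interior of a maximal cone of $\Delta^+$. The zero set of $\varphi$ is denoted by $Z(\varphi)$.
\end{definition}

\begin{lemma}
An admissible function has the form (\ref{Adm}) in every chart, with the same tropical points $h$ and the same coefficients $c_h$. In particular, it is convex and piecewise linear in every chart.
\end{lemma}

\begin{proof}
The conditions on $\eta$ and the $c_h$ define a rational polyhedral cone, so we may assume that they are integral. Then $P=y^\eta\prod_hF_h^{c_h}$ is a product of theta functions and a frozen Laurent monomial. By (T1), in an adjacent seed we have $P=(x')^m\prod_hF_{h'}(y')^{c_h}$, where the first $n$ coordinates of $m$ are $\sum_hc_hh'$. Since $P$ lies in the field of $y$-variables, $(x')^m=(y')^{\eta'}$ for some $\eta'$, and so $B'\eta'=\sum_hc_hh'$.

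Now $\varphi(g)$ is the max-plus evaluation of $P$ at $y_i=d_ig_i$. The max-plus form of the mutation (\ref{Exchange}) of $y$-variables is exactly (\ref{Trop}).
\end{proof}

If $\varphi$ is admissible and non-negative, then $Z(\varphi)$ is a convex cone in every chart.

\begin{example}\label{Examples}
By (T4), $F_{-e_i}$ contains the monomial $y_i$, so $f_{-e_i}(g)\geq d_i[g_i]_+$. Also $f_{e_i}=f_{\one}=0$.
\begin{itemize}
\item[(a)] The function $\varphi_t=f_{\one}+\sum_if_{-e_i}$, formed in the chart $t$, is strict, admissible and non-negative. Its zero set is the negative orthant of $t$.
\item[(b)] Take $\eta=-\one$ and write $B\eta=\one+\sum_ia_ie_i-\sum_ic_ie_i$ with $a_i\geq0$ and $c_i\geq2$. We obtain a strict admissible function $\Phi$ with $\Phi(g)\geq\sum_id_i|g_i|$. We fix such a function.
\end{itemize}
\end{example}

\begin{lemma}\label{Restrict}
Let $\varphi$ be strict, admissible and non-negative. Suppose that $\varphi(-e_r)=0$ for all $r$ in a non-empty set $R$, and put $J=I\setminus R$. Then
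$$\varphi_J(g_J)=\varphi\Big(g-N\sum_{r\in R}e_r\Big)\qquad(N\gg0)$$
defines a strict, admissible and non-negative function for $B_J$. It vanishes on the projection of $Z(\varphi)$. The construction commutes with mutations in $J$.
\end{lemma}

\begin{proof}
We have $\eta_r=0$ for $r\in R$, so $B_J\eta_J=\sum_hc_hh_J$. By (T4), $\varphi_J=\langle\eta_J,\cdot\rangle+\sum_hc_hf_{h_J}$. Corollary \ref{Projection} shows that this function is admissible. It is strict because the projection is an open map. The statement on zeros follows from the convexity of $Z(\varphi)$. Finally, mutations in $J$ commute with translations by $e_r$ for $r\in R$.
\end{proof}

\subsection{Zero sets}

\begin{proposition}\label{Zeros}
Suppose that $B$ has a reddening sequence. Then the zero set of a strict, admissible and non-negative function is a cone of the fan $\Delta^-$.
\end{proposition}

We prove the proposition by induction on $n$, the case $n=0$ being trivial. The next two lemmas use only ($*$) and the proposition for proper restrictions. Once the induction is complete, they therefore hold under the assumption ($*$) alone.

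\begin{lemma}\label{Local}
Let $\varphi$ be strict, admissible and non-negative. If $Z(\varphi)$ contains a non-zero point of $\Delta^-$, then $Z(\varphi)$ is a cone of $\Delta^-$.
\end{lemma}

\begin{proof}
The function $\varphi$ is linear on the negative orthant of every chart, so its zeros there form a face. Choose a chart in which this face $C$ has maximal dimension. It is spanned by the $-e_r$ with $r$ in a non-empty set $R$. Put $J=I\setminus R$.

Suppose that $\varphi_J$ has a non-trivial zero. By induction, after mutations in $J$ we have $\varphi_J(-e_j)=0$ for some $j\in J$. Then $\varphi(-e_j)=0$, which contradicts maximality. Hence $Z(\varphi_J)=\{0\}$, and $Z(\varphi)$ lies in the linear span of $C$. It remains to exclude a zero $g$ that has a positive coordinate.

First assume that $|R|\geq2$. Choose a point $p$ in the relative interior of $C$ that is not a multiple of $g$. The segment from $p$ to $g$ leaves $C$ at a point $p'\neq0$. Let $R'$ be the support of $p'$, and put $J'=I\setminus R'$. The coordinates of $g$ in the non-empty set $R\setminus R'$ are positive. So $\varphi_{J'}$ vanishes at both $g_{J'}$ and $-g_{J'}$. By induction $Z(\varphi_{J'})$ is a simplicial cone, which is a contradiction.

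Now assume that $R=\{r\}$. Then $Z(\varphi)$ is the line $\R e_r$. After mutation at $r$ it becomes the union of the rays through
$$-e_r+\sum_i[b_{ir}]_+e_i\qquad\text{and}\qquad e_r-\sum_i[-b_{ir}]_+e_i.$$
This union is convex, so the rays are opposite. Hence the column $r$ and the row $r$ of $B$ vanish, and (\ref{Adm}) gives $\sum_hc_hh_r=0$. As $r$ is an isolated vertex, interior points of maximal cones have $h_r\neq0$. By strictness there is an $h$ with $c_h>0$ and $h_r<0$. By (T4), $F_h$ contains $y_r$. Since $\eta_r=0$, we get $\varphi(e_r)>0$, which is again a contradiction.
\end{proof}

Let $\psi$ be strict and admissible, and suppose that $\psi$ is non-positive at some non-zero point. Put
$$\mu(\psi)=\max_{g\neq0}\frac{-\psi(g)}{\Phi(g)}\geq0,\qquad\psi^\sharp=\psi+\mu(\psi)\Phi.$$
Then $\psi^\sharp$ is strict, admissible and non-negative, and it has a non-trivial zero. If $\psi$ is non-negative, then $\psi^\sharp=\psi$.

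\begin{definition}
A non-zero tropical point $q$ is {\it good} if there is a strict admissible function $\psi$ such that $\psi(q)\leq0$ and $Z(\psi^\sharp)\subseteq\Delta^-$.
\end{definition}

\begin{lemma}\label{Good}
Let $q$ be a non-zero tropical point.
\begin{itemize}
\item[(a)] If $q$ is good, then $Z(\psi^\sharp)\subseteq\Delta^-$ for {\it every} strict admissible $\psi$ with $\psi(q)\leq0$.
\item[(b)] If some admissible function is negative both at $q$ and at a point of $\Delta^-$, then $q$ is good.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), let $\psi_0$ and $\psi_1$ be strict, admissible and non-positive at $q$. So is $\psi_s=(1-s)\psi_0+s\psi_1$ for $0\leq s\leq1$. In some chart, choose a finite complete fan of pointed cones on which $\psi_0$, $\psi_1$ and $\Phi$ are linear. Let $E_s$ be the set of its rays on which $\psi_s^\sharp$ vanishes. This set is not empty. By continuity, $E_{s'}\subseteq E_s$ for all $s'$ close to $s$.

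By Lemma \ref{Local}, we have $Z(\psi_s^\sharp)\subseteq\Delta^-$ if and only if some ray of $E_s$ lies in $\Delta^-$, and this holds if and only if all of them do. The condition is therefore locally constant in $s$, which proves (a).

For (b), the non-zero points of $\Delta^-$ are good by Example \ref{Examples}(a). Add a small positive multiple of $\Phi$ to the given function. The result is strict and still negative at both points, and we apply (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Zeros}]
Let $\varphi$ be such a function, with $Z(\varphi)\neq\{0\}$. The fan $\Delta^-=\Delta^+$ contains both orthants of every chart. So a function that is linear and non-zero in some chart is negative at a point of $\Delta^-$. We distinguish two cases.

Suppose that $B\kappa=0$ for some $\kappa\neq0$. Both linear functions $\pm\langle\kappa,\cdot\rangle$ are admissible. If they do not vanish on $Z(\varphi)$, choose the sign of $\kappa$ such that $\langle\kappa,\cdot\rangle$ is negative at a zero of $\varphi$, and put $\varphi'=\varphi$. Otherwise put $\varphi'=\varphi+\varepsilon\langle\kappa,\cdot\rangle$, where $\varepsilon\geq0$ is maximal such that $\varphi'$ is non-negative. In both situations $Z(\varphi)\subseteq Z(\varphi')$. By piecewise linearity, $\varphi'$ has a zero $q$ with $\langle\kappa,q\rangle<0$. By Lemma \ref{Good}, $q$ is good and $Z(\varphi')\subseteq\Delta^-$.

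Suppose that $B$ is invertible, and let $q\neq0$ be a zero of $\varphi$. For every integral $h\in\Delta^+$ the function $\psi_h=\langle B^{-1}h,\cdot\rangle+f_h$ is admissible. It is linear in a chart in which $h\geq0$. We have $\sum_hc_h\psi_h(q)=\varphi(q)=0$. So either some $\psi_h(q)$ is negative, or $\psi_h(q)=0$ for an interior point $h$ of a maximal cone. On that cone $h\mapsto\psi_h(q)$ is a non-zero linear function, so it is negative at another integral point. In both situations Lemma \ref{Good} shows that $q$ is good and that $Z(\varphi)\subseteq\Delta^-$.

In both cases Lemma \ref{Local} completes the proof.
\end{proof}

\section{The existence of reddening sequences}

We need the lowest terms of the cluster monomials. By Fomin-Zelevinsky \cite[Section 5]{FZ4} and \cite{GHKK}, for integral $h\in\Delta^+$ the polynomial $F_h$ has a monomial $y^{m(h)}$ that is divisible by all its other monomials. The vectors $\check h=h+Bm(h)$ are the $g$-vectors for the matrix $-B$. So they are the integral points of $-\Delta^-$.

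Suppose that $B\eta=\sum_hc_h\check h$ with $c_h\geq0$. Then the function
\begin{align}\label{Bottom}
H=\Big\langle\eta-\sum_hc_hm(h),\ \cdot\ \Big\rangle+\sum_hc_hf_h
\end{align}
is admissible. It satisfies $H\geq\langle\eta,\cdot\rangle$, with equality on the positive orthant.

\begin{theorem}\label{Dichotomy}
Suppose that all theta functions of $B$ are Laurent polynomials. Then exactly one of the following statements holds:
\begin{itemize}
\item[(a)] The matrix $B$ has a reddening sequence.
\item[(b)] Some restriction of $B$ is of Markov type.
\end{itemize}
\end{theorem}

\begin{proof}
The statements exclude each other by Lemma \ref{Easy} and Proposition \ref{Extension}. Assume that (b) fails. By (T1) and (T4), all restrictions inherit our hypotheses. By induction on $n$ we may therefore assume ($*$), and Section \ref{Convex} applies. Fix a chart.

{\it Step 1: Some unit vector $p=e_j$ is good.} If $B$ is invertible, put $\eta=B^{-1}\one$. The linear function $\langle\eta,\cdot\rangle$ is admissible. Since $\langle\eta,\one\rangle=\langle\eta,B\eta\rangle=0$, the vector $\eta$ has a positive coordinate $\eta_i$ and a negative coordinate $\eta_j$. So the function is negative at $-e_i\in\Delta^-$ and at $e_j$.

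Otherwise choose $\kappa$ with $B\kappa=0$ and $\kappa_j<0$ for some $j$. The weights $-d_i\kappa_i$ define a grading, which is not an obstruction. So $\langle\kappa,\check h\rangle>0$ for some cluster variable. The admissible function $\langle\kappa,\cdot\rangle$ is negative at $-\check h\in\Delta^-$ and at $e_j$. In both cases Lemma \ref{Good}(b) applies.

{\it Step 2: The vectors $\check h$ span $\R^n$ as a convex cone.} Let $K$ be the closed convex cone that they span. Suppose that
$$K^\vee=\{\delta\colon\langle\delta,g\rangle\geq0\text{ for all }g\in K\}$$
is not zero. The cone $K$ contains the positive orthant, so $K^\vee$ lies in the positive orthant.

All coordinates of a non-zero $\delta\in K^\vee$ are positive. Indeed, if $\delta_k=0$, then by Corollary \ref{Projection} the fan $\Delta^-(B_{I\setminus\{k\}})$ lies in a half-space. This contradicts ($*$).

The form $-\langle\delta',B\delta\rangle$ is skew-symmetric. Apply the minimax theorem to it on a compact convex base of $K^\vee$. We obtain a non-zero $\delta\in K^\vee$ with $-\langle\delta',B\delta\rangle\geq0$ for all $\delta'\in K^\vee$. This means that $-B\delta\in K$.

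Furthermore, there is a vector $\eta_0$ such that $B\eta_0$ lies in the interior of $K$. Otherwise a non-zero $\delta'\in K^\vee$ would vanish on the image of $B$. The weights $d_i\delta_i'$ would then define a grading that is an obstruction.

For $\varepsilon>0$ put $\eta=-\delta+\varepsilon\eta_0$. Then $B\eta$ lies in the interior of $K$. So we can write $B\eta=\sum_hc_h\check h$ with $c_h\geq0$ and $c_{\one}>0$. The function $H$ from (\ref{Bottom}) is strict, and $H(p)=\langle\eta,p\rangle$ tends to $-\langle\delta,p\rangle<0$ for $\varepsilon\to0$. Hence $\mu(H)\geq c$ for all small $\varepsilon$, where $c>0$ does not depend on $\varepsilon$.

Since $p$ is good, $H^\sharp$ vanishes at a non-zero point $q\in\Delta^-$. We have $-q\in K$, so $\langle\delta,q\rangle\leq0$. Therefore,
$$c\,\Phi(q)\leq-H(q)\leq\langle\delta,q\rangle-\varepsilon\langle\eta_0,q\rangle\leq\varepsilon\,|\langle\eta_0,q\rangle|.$$
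For small $\varepsilon$ this contradicts Example \ref{Examples}(b). Thus $K=\R^n$. A dense convex cone is the whole space, so Step 2 is complete.

{\it Step 3: Conclusion.} By Step 2 there is a relation $\sum_hc_h\check h=0$ with $c_h\geq0$ and $c_{\one}>0$. Form the function $H$ from (\ref{Bottom}) with $\eta=0$. It is strict and non-negative, and it vanishes on the positive orthant. In particular, it vanishes at the good point $p$. By Lemma \ref{Good}(a), the positive orthant lies in $\Delta^-$. So $\Delta^+$ and $\Delta^-$ have a common interior point, and $B$ has a reddening sequence.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{Main}
For a skew-symmetrizable integer matrix $B$ the following statements are equivalent:
\begin{itemize}
\item[(a)] The matrix $B$ has a reddening sequence.
\item[(b)] For some seed, the $g$-vector fan is not contained in a closed half-space.
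\item[(c)] The min-plus exchange relations (\ref{Frieze}) have no non-zero real solution that is non-negative in every seed.
\end{itemize}
\end{theorem}

\begin{proof}
The implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) are contained in Lemma \ref{Easy} and its proof. Assume (c). By Proposition \ref{Polynomial} all theta functions are Laurent polynomials. By Proposition \ref{Extension} no restriction is of Markov type. Theorem \ref{Dichotomy} gives (a).
\end{proof}

Let $\mathcal{A}$ be a cluster algebra of geometric type with inverted frozen variables. If $\mathcal{A}$ is locally acyclic in the sense of Muller \cite{MullerLA}, then there are finitely many seeds $t_\alpha$ and subsets $J_\alpha\subseteq I$ with two properties. The restrictions $B^{t_\alpha}_{J_\alpha}$ are acyclic, and the products $M_\alpha$ of the variables of $t_\alpha$ at $I\setminus J_\alpha$ generate the unit ideal of $\mathcal{A}$.

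\begin{corollary}\label{LA}
Every locally acyclic cluster algebra has a reddening sequence. More generally, it suffices that the $M_\alpha$ generate the unit ideal and that every $B^{t_\alpha}_{J_\alpha}$ has a reddening sequence.
\end{corollary}

\begin{proof}
An acyclic matrix has a reddening sequence, obtained by mutating at every vertex once in an order compatible with the arrows. So it is enough to prove the second statement.

Let $u$ be a non-negative frieze. Give the initial cluster variables the weights $u_i$ and the frozen variables the weight $0$. The minimal weight of a term defines a valuation $\nu$, which is non-negative on $\mathcal{A}$. Since the $M_\alpha$ generate the unit ideal, we have $\nu(M_\alpha)=0$ for some $\alpha$. So $u^{t_\alpha}$ vanishes outside of $J_\alpha$, and it defines a non-negative frieze of $B^{t_\alpha}_{J_\alpha}$. By Lemma \ref{Easy} this frieze is zero. Hence $u=0$, and Theorem \ref{Main} applies.
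\end{proof}

\begin{corollary}
Suppose that $B$ satisfies condition (c) of Theorem \ref{Main}; for example, suppose that $B$ defines a locally acyclic cluster algebra. Let $\mathcal{U}$ be the upper cluster algebra with principal coefficients.
\begin{itemize}
\item[(a)] The theta functions form a basis of $\mathcal{U}$, that is, the full Fock-Goncharov conjecture holds.
\item[(b)] Choose for every integral extended tropical point an element of $\mathcal{U}$ that is pointed at it in all seeds. Then these elements form a basis of $\mathcal{U}$ that contains all cluster monomials.
\item[(c)] If $B$ is skew-symmetric, then the generic cluster characters form a basis of $\mathcal{U}$. Moreover, the quantum theta functions form a basis of the quantum upper cluster algebra.
\end{itemize}
\end{corollary}

\begin{proof}
These statements are known for matrices with a reddening sequence. See \cite[Section 8]{GHKK} for (a), Qin \cite[Section 1.2]{QinBases} for (b) and the generic basis, and Davison-Mandel \cite{DM} for the quantum theta basis.
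\end{proof}

\begin{remark}\label{Criterion}
Suppose that $B$ has a reddening sequence, as is the case for all unipotent subgroups. By Proposition \ref{Zeros} and Example \ref{Examples}(a), an integral tropical point is the $g$-vector of a cluster monomial if and only if it is a zero of a strict, admissible and non-negative function. This characterizes the cluster monomials among the elements of the dual canonical basis. We do not know whether every real element satisfies the criterion.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} E. Bucher, J. Machacek, {\it Reddening sequences for Banff quivers and the class $\mathcal{P}$}, SIGMA 16 (2020), 049.

\bibitem{Cao} P. Cao, {\it $F$-invariant in cluster algebras}, arXiv:2306.11438.

\bibitem{CL} P. Cao, F. Li, {\it The enough $g$-pairs property and denominator vectors of cluster algebras}, Math. Ann. 377 (2020).

\bibitem{DM} B. Davison, T. Mandel, {\it Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021).

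\bibitem{Fei} J. Fei, {\it Tropical $F$-polynomials and general presentations}, arXiv:1911.10513.

\bibitem{FZ1} S. Fomin, A. Zelevinsky, {\it Cluster algebras I: Foundations}, J. Amer. Math. Soc. 15 (2002).

\bibitem{FZ4} S. Fomin, A. Zelevinsky, {\it Cluster algebras IV: Coefficients}, Compos. Math. 143 (2007).

\bibitem{GSV} M. Gekhtman, M. Shapiro, A. Vainshtein, {\it Cluster algebras and Poisson geometry}, Mosc. Math. J. 3 (2003).

\bibitem{GS} A. Goncharov, L. Shen, {\it Donaldson-Thomas transformations of moduli spaces of $G$-local systems}, Adv. Math. 327 (2018).

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich, {\it Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{KKKO} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, {\it Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{Keller} B. Keller, {\it On cluster theory and quantum dilogarithm identities}, arXiv:1102.4148.

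\bibitem{Kempf} G. Kempf, {\it Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem{Lad} S. Ladkani, {\it On cluster algebras from once punctured closed surfaces}, arXiv:1310.4454.

\bibitem{Lampe} P. Lampe, {\it Quantum cluster algebras of type A and the dual canonical basis}, Proc. London Math. Soc. 108 (2014).

\bibitem{LM} J. Lawson, M. Mills, {\it Properties of minimal mutation-infinite quivers}, J. Combin. Theory Ser. A 155 (2018).

\bibitem{Mills} M. Mills, {\it On the relationship between green-to-red sequences, local-acyclicity, and upper cluster algebras}, arXiv:1804.00479.

\bibitem{MullerLA} G. Muller, {\it Locally acyclic cluster algebras}, Adv. Math. 233 (2013).

\bibitem{MullerGreen} G. Muller, {\it The existence of a maximal green sequence is not invariant under quiver mutation}, Electron. J. Combin. 23 (2016).

\bibitem{QinTri} F. Qin, {\it Triangular bases in quantum cluster algebras and monoidal categorification conjectures}, Duke Math. J. 166 (2017).

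\bibitem{QinBases} F. Qin, {\it Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. 26 (2024).

\bibitem{QinDual} F. Qin, {\it Dual canonical bases and quantum cluster algebras}, arXiv:2003.13674.

\bibitem{Seven} A. Seven, {\it Maximal green sequences of exceptional finite mutation type quivers}, SIGMA 10 (2014), 089.

\end{thebibliography}

\end{document}
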